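\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\def\J{{\mathbf J}}
\def\h{{\mathbf h}}
\def\x{{\mathbf x}}
\def\n{{\mathbf n}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\lra{\leftrightarrow}

\title[Scaling relations]{Scaling relations for Dyson's long-range Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Camia, Jiang and Newman~\cite{CJN23,CJN26} proved that the Ursell functions of an Ising ferromagnet are monotone in the couplings, so that the first Lee--Yang zero moves towards the origin as the temperature is lowered. Scaling theory~\cite{EF63,Wid65,Suz67} predicts much more. A single length should govern this zero and all Ursell functions above the critical temperature, and the same length should govern the magnetization and the susceptibility below it. We use the monotonicity to prove this for Dyson's long-range chain~\cite{Dys69}, for every decay exponent strictly between the mean-field range and the inverse-square case. The proof needs no small parameter and no reflection positivity.

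Given a finite set $V$, couplings $\J=(J_{xy})$ with $J_{xy}\geq0$ on its unordered pairs, and a field $\h=(h_x)$, let $\langle\cdot\rangle_{\h}$ be the expectation on $\{-1,+1\}^V$ with weight
\[\exp\Big[\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Big].\]
We omit $\h$ when it is zero, and semicolons denote joint cumulants. The \textit{Ursell function} $u_k$ is the joint cumulant of $k$ spins at zero field.

Fix $\alpha\in(1/2,1)$ and $J:\N\to(0,\infty)$ such that $n^{1+\alpha}J(n)$ is bounded away from $0$ and $\infty$. \textit{Dyson's chain} has couplings $\beta J(|x-y|)$ on $\Z$. Set
\[a:=\frac{1-\alpha}{2},\qquad b:=\frac{1+\alpha}{2},\qquad \delta:=\frac ba,\]
so that $a+b=1$ and $b-a=\alpha$. For the model on $\{1,\dots,n\}$, let $S_n$ be the total spin and $D(n):=\langle S_n^2\rangle$. For a constant field $h>0$, define
\[M(\beta,h):=\lim_{n\to\infty}\frac{\langle S_n\rangle_h}{n},\qquad m^*(\beta):=M(\beta,0+),\qquad \chi(\beta):=\frac{\partial M}{\partial h}(\beta,0+).\]
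The critical point $\beta_c:=\inf\{\beta:m^*(\beta)>0\}$ lies in $(0,\infty)$~\cite{Dys69}. For $\beta<\beta_c$, the susceptibility $\chi(\beta)=\sum_x\langle\sigma_0\sigma_x\rangle$ is finite, and it diverges as $\beta\uparrow\beta_c$~\cite{ABF87,Sim80}. For such $\beta$, the \textit{Lee--Yang gap} and the summed Ursell functions are
\[\theta(\beta):=\inf\{x>0:\langle e^{ixS_n}\rangle=0\text{ for some }n\},\qquad \chi_{2k}(\beta):=\lim_{n\to\infty}\frac{u_{2k}(S_n,\dots,S_n)}{n}.\]
Positive constants $c,C$ depend only on $J$ unless stated otherwise. We write $\asymp$ for a ratio between $c$ and $C$, and $\approx$ for a ratio between $|\ln t|^{-C}$ and $|\ln t|^{C}$.

\begin{theorem}\label{thm:main}
For every $\alpha\in(1/2,1)$ and all sufficiently small $t>0$,
\[\chi(\beta_c-t)\approx\chi(\beta_c+t)\approx m^*(\beta_c+t)^{1-\delta},\qquad \theta(\beta_c-t)\approx m^*(\beta_c+t)^{\delta}.\]
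\end{theorem}

On each side of $\beta_c$ separately there is no logarithmic loss. Define
\[\xi=\xi(\beta):=\chi(\beta)^{1/\alpha}\text{ if }\beta<\beta_c,\qquad \xi(\beta_c):=\infty,\qquad \xi(\beta):=m^*(\beta)^{-1/a}\text{ if }\beta>\beta_c.\]
The estimates on $D(n)$ below identify $\xi$ as the length at which an interval stops looking critical.

\begin{theorem}\label{thm:side}
The following hold uniformly in $\beta$ near $\beta_c$, $n,k\in\N$ and $0<h\leq1$.
\begin{enumerate}[(a)]
\item If $\beta\leq\beta_c$, then $D(n)\asymp n\min\{n,\xi\}^{\alpha}$ and $M(\beta,h)\asymp\min\{\xi^\alpha h,h^{1/\delta}\}$.
\item If $\beta>\beta_c$, then $D(n)\asymp n^2\min\{n,\xi\}^{-2a}$, $M(\beta,h)\asymp\xi^{-a}+h^{1/\delta}$ and $\chi(\beta)\asymp\xi^\alpha$.
\item If $\beta<\beta_c$, then $\theta(\beta)\asymp\xi^{-b}$ and
\[c^k\xi^{2kb-1}\leq\frac{(-1)^{k-1}\chi_{2k}(\beta)}{(2k)!}\leq C^k\xi^{2kb-1}.\]
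\end{enumerate}
\end{theorem}

The \textit{ring} $\T_L:=\Z/L\Z$ has couplings $\beta J(|x-y|)$, where $|x-y|$ is the distance on the ring. Its critical specific heat $\mathcal C_L$ is $L^{-1}$ times the variance of $\sum_{\{x,y\}}J(|x-y|)\sigma_x\sigma_y$ at $\beta_c$. Throughout, $L,R,r,\ell$ denote powers of two.

\begin{corollary}\label{cor:exp}
Suppose that one of the four exponents in
\begin{gather*}
\chi(\beta_c-t)=t^{-\gamma+o(1)},\qquad \chi(\beta_c+t)=t^{-\gamma'+o(1)},\\
m^*(\beta_c+t)=t^{\hat\beta+o(1)},\qquad \theta(\beta_c-t)=t^{\Delta+o(1)}
\end{gather*}
exists. Then all four exist, $\xi(\beta_c\pm t)=t^{-\nu+o(1)}$ with the same $\nu\in(0,\infty)$ for both signs, and
\[\gamma=\gamma'=\hat\beta(\delta-1)=\alpha\nu,\qquad \Delta=\hat\beta+\gamma,\qquad 2\hat\beta+\gamma=\nu.\]
Moreover, $|\chi_{2k}(\beta_c-t)|=t^{-\gamma-(2k-2)\Delta+o(1)}$ for each $k$, and $\mathcal C_L=L^{\max\{0,2/\nu-1\}+o(1)}$.
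\end{corollary}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:side} are unconditional. We do not prove that $\nu$ exists, and we expect that $\approx$ can be replaced by $\asymp$. Since $\delta>3$, Theorem~\ref{thm:main} rules out the mean-field pair $\gamma=1$, $\hat\beta=1/2$.
\end{remark}

\begin{remark}
The predictions for long-range models go back to~\cite{FMN72}. For reflection positive couplings, see~\cite{AF88} for mean-field exponents when $\alpha<1/2$, \cite{ADS15} for continuity of the transition and~\cite{Pan23} for the two-point function. Non-classical exponents were obtained near $\alpha=1/2$ for hierarchical models~\cite{BS75} and weakly coupled $|\varphi|^4$ models~\cite{Sla18}. For long-range percolation, Hutchcroft~\cite{Hut25} computed $\delta$ and proved the scaling relations on the subcritical side. Relations across the critical point were proved for planar percolation by Kesten~\cite{Kes87} and for planar random-cluster models in~\cite{DM22}. The planar Ising counterpart of the estimate on $\theta$ is in~\cite{BCS26}. Scaling relations for the three-dimensional Ising model are the subject of the recent preprint~\cite{3D26}, which we do not use.
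\end{remark}

We next list the inequalities that we need for a finite ferromagnet. Write $G(x,y):=\langle\sigma_x\sigma_y\rangle$. Let $G_S$ be the same function for the model restricted to $S$, extended by zero. For a function $\Psi$ and a vector $\lambda$, put $\Psi(\lambda):=\sum_x\lambda(x)\Psi(x)$, and likewise in each variable of a function of two variables. Griffiths' inequalities are used without comment.

The GHS inequality~\cite{GHS70} says that $\langle\sigma_x;\sigma_y;\sigma_z\rangle_{\h}\leq0$ for $\h\geq0$. Hence $\langle\sigma_x;\sigma_y\rangle_{\h}\leq G(x,y)$ and $\langle\sigma_x\rangle_{\h}\leq G(x,\h)$. The Simon--Lieb inequality~\cite{Sim80,Lie80,BFS82} says that, for $x\in S$,
\begin{equation}\label{eq:SL}
G(x,u)\leq G_S(x,u)+\sum_{y\in S,\,z\notin S}G_S(x,y)J_{yz}G(z,u).
\end{equation}
Let $X=\sum_x\lambda(x)\sigma_x$ with $\lambda\geq0$. By the Lee--Yang theorem~\cite{LY52,New75}, there are $\theta_j>0$ with
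\begin{equation}\label{eq:LY}
\langle e^{zX}\rangle=\prod_j(1+z^2/\theta_j^2).
\end{equation}
In particular, $\langle e^{zX}\rangle\leq e^{z^2\langle X^2\rangle/2}$ for real $z$. Convexity of $\ln\langle e^{zX}\rangle$ and of $\cosh\sqrt{\cdot}$ gives
\begin{equation}\label{eq:Jensen}
z\langle X\rangle_{z\lambda}\geq\ln\langle e^{zX}\rangle\geq\ln\cosh\big(z\langle X^2\rangle^{1/2}\big)\geq z\langle X^2\rangle^{1/2}-\ln2,\quad \forall z\geq0.
\end{equation}
Finally, by~\cite{Shl86} and~\cite[Theorem~1]{CJN26}, for arbitrary and possibly repeated arguments,
\begin{equation}\label{eq:CJN}
(-1)^{k-1}u_{2k}\text{ is nonnegative and nondecreasing in every coupling.}
\end{equation}

From now on, $\beta\in[\beta_c/2,2\beta_c]$. On the ring, define
\[f_L:=L^{-2b}\Big(\sum_{x\in\T_L}\sigma_x\Big)^2,\qquad v_L(\beta):=\langle f_L\rangle,\qquad \Lambda_L(\beta):=v_L'(\beta).\]
Given Theorem~\ref{thm:side}, Theorem~\ref{thm:main} is the assertion that $\xi(\beta_c+t)\approx\xi(\beta_c-t)$. As in~\cite{Kes87,DM22}, we obtain it by showing that $\Lambda_L$ varies little across the critical window. The main step is the following factorization.

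\begin{proposition}\label{prop:main}
There are smooth functions $\rho_{R,L}(\beta)$ with the following property. For every $N\geq1$, with constants depending on $N$, if $8\leq R\leq L\leq N\xi(\beta)$ then
\[\Lambda_L\asymp\rho_{R,L}\Lambda_R,\qquad c(L/R)^c\leq\rho_{R,L}\leq CL/R,\qquad |\rho_{R,L}'|\leq C(L/R)^3\Lambda_L.\]
\end{proposition}

We begin with three lemmas on the size of the fluctuations, and deduce Theorem~\ref{thm:side} from them. An arc of $\T_L$ with at most $L/2+1$ sites has the same couplings as an interval of $\Z$. For $h>0$, the magnetization of the ring tends to $M(\beta,h)$ as $L\to\infty$, because the pressures converge and their limit is differentiable. The \textit{cut-off at $r$} is the ring with all couplings of length greater than $r$ removed.

For $k\in\N$, put
\[\varphi_k:=2\beta\sum_{|x|\leq k}G_{[-k,k]}(0,x)\sum_{j>k-|x|}J(j),\]
and define $\varphi_k^r$ by keeping only $j\leq r$. Let $s_n:=\sum_xG_{[-2n,2n]}(0,x)$. Considering the translates of $[-2n,2n]$ inside $[1,8n]$ gives $s_n\leq D(8n)/n$. Averaging over $k$, as in~\cite{BB24}, and using $\alpha<1$, we get
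\begin{equation}\label{eq:phi}
\min_{n\leq k<2n}\varphi_k\leq Cn^{-\alpha}s_n,\qquad \min_{n\leq k<2n}\varphi_k^r\leq Cr^{2a}n^{-1}s_n.
\end{equation}
Now sum~\eqref{eq:SL} over $u$. If the first minimum is at most $1/2$, then $\sum_uG(0,u)\leq2s_n$, both on $\Z$ for $\beta<\beta_c$ and on $\T_L$ for $L\geq8n$. If the second minimum is at most $1/2$, the same bound holds for the cut-off at $r$.

\begin{lemma}\label{lem:D}
There is $C_0$ such that, for powers of two $n\leq n'$,
\begin{equation}\label{eq:Dyson}
\frac{D(n)}{n^2}\leq\frac{D(n')}{n'^2}+C_0n^{-2a},\qquad D(n)\leq n^2\xi^{-2a}\mathbf 1_{\beta>\beta_c}+C_0n^{2b}.
\end{equation}
For all $n\in\N$, $D(n)\geq cn\min\{n,\xi\}^\alpha$ if $\beta<\beta_c$, and $D(n)\geq cn^{2b}$ if $\beta\geq\beta_c$.
\end{lemma}
\begin{proof}
The first bound is Dyson's argument. Split $[1,2n]$ into halves with total spins $S,S'$, and lower all couplings between the halves to $z=cn^{-2b}$. The proof of~\eqref{eq:Jensen} applies to the symmetric variable $SS'$ and gives $\langle SS'\rangle\geq D(n)-z^{-1}\ln2$. Thus $D(2n)\geq4D(n)-Cn^{2b}$, and we iterate.

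By~\eqref{eq:Jensen}, $\limsup_nD(n)/n^2\leq(m^*)^2$. This gives the second bound for $\beta\neq\beta_c$, and it extends to $\beta_c$ by continuity from below.

For $\beta<\beta_c$, \eqref{eq:phi} shows that $s_n\geq\min\{cn^\alpha,\chi/2\}$, which gives the lower bound on $D$. Let $\beta\uparrow\beta_c$ for the last assertion.
\end{proof}

We record a consequence of~\eqref{eq:Jensen}. If $0<h\leq1$, $k=\lfloor h^{-1/b}\rfloor$ and $D(k)\geq ck^{2b}$, then
\begin{equation}\label{eq:Mlower}
k^{-1}\langle S_k\rangle_h\geq ch^{1/\delta}.
\end{equation}
The matching upper bound is the only place where $\alpha>1/2$ enters. As in~\cite{Hut25}, we use cut-offs to show that nearly Gaussian behaviour leads to a contradiction.

\begin{lemma}\label{lem:hyper}
Let $n\leq L/2$ be a power of two with $D(n)\leq Bn^{2b}$. With constants depending on $B$, the cut-off at $r$ has susceptibility at most $Cr^\alpha$ for $r\leq cn$, and the magnetization of $\T_L$ in a field $h>0$ is at most $C(h^{1/\delta}+n^{-a})$. The last bound also holds for $M(\beta,h)$.
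\end{lemma}
\begin{proof}
By~\eqref{eq:Dyson}, $s_k\leq Ck^\alpha$ for powers of two $k\leq n/8$. The second minimum in~\eqref{eq:phi}, at scale $k$, is then at most $C(r/k)^{2a}$. Taking $k/r$ to be a large constant proves the first assertion.

Let $r\asymp n$ be the largest admissible cut-off; we may assume that $n$ is large. For the cut-off at $\ell$, define
\[P_\ell(y):=\frac1L\ln\langle e^{y\sum_x\sigma_x}\rangle,\qquad \Gamma_\ell(m):=\sup_{y\geq0}\,[ym-P_\ell(y)],\qquad \epsilon_\ell:=\sum_{x\in\T_L,\,|x|>\ell}\beta J(|x|).\]
If translation-invariant couplings grow at rate $\dot J(x)\geq0$, then for $0\leq m<1$,
\[\dot\Gamma(m)=-\frac12\sum_x\dot J(x)\big[\langle\sigma_0\sigma_x\rangle_y-G(0,x)\big],\]
where $y$ is the field with magnetization $m$. By GHS, the bracket lies in $[m^2-G(0,x),m^2]$. Add the couplings one dyadic range at a time. Since $\ell^{-2b}\ell^\alpha=1/\ell$, we obtain
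\begin{equation}\label{eq:Gamma}
0\leq\Gamma_r(m)-\Gamma_\ell(m)+\tfrac12(\epsilon_\ell-\epsilon_r)m^2\leq C/\ell,\quad \forall \ell\leq r.
\end{equation}
Likewise, the function $\Gamma$ of the full ring satisfies $\Gamma(m)\geq\Gamma_r(m)-\epsilon_rm^2/2$.

We show that, for a small constant $\eta$, there is no $m\in(0,1)$ with
\begin{equation}\label{eq:bad}
\max\{2/r,\Gamma_r(m)\}\leq\eta m^{1/a}.
\end{equation}
Suppose that there is one. Let $\ell$ be maximal with $\ell\leq1/(\eta m^{1/a})$, and put $\epsilon:=\epsilon_\ell-\epsilon_r$. Then $1\leq\ell\leq r/2$, so $\epsilon\asymp\ell^{-\alpha}$, and
\begin{equation}\label{eq:large}
\epsilon m^2\ell\geq c\eta^{-2a}.
\end{equation}
By~\eqref{eq:Gamma}, $|\Gamma_\ell(s)-\epsilon s^2/2|\leq C/\ell$ for $0\leq s\leq m$. Let $0\leq y\leq y_0:=\epsilon m/2$. By~\eqref{eq:large}, the concave function $s\mapsto ys-\Gamma_\ell(s)$ is smaller at $m$ than at $y/\epsilon$, so its maximum is attained in $[0,m]$. Therefore $|P_\ell(y)-y^2/(2\epsilon)|\leq C/\ell$ on $[0,y_0]$.

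By~\eqref{eq:LY}, $q\mapsto P_\ell(\sqrt q)-q/(2\epsilon)$ has a nonnegative third derivative. For $q\geq y_0^2$ it thus lies above its quadratic interpolant at $0,y_0^2/2,y_0^2$. Hence, for any $Q\geq2$,
\[yQm-P_\ell(y)\leq yQm-\frac{y^2}{2\epsilon}+\frac{CQ^4}{\ell},\quad \forall y\in[0,4\epsilon Qm].\]
If $\eta$ is small in terms of $Q$, the right side is negative at $y=4\epsilon Qm$, by~\eqref{eq:large}. Since $P_\ell(y)\leq y$, this forces $Qm<1$. By concavity it also gives $\Gamma_\ell(Qm)\leq\epsilon Q^2m^2/2+CQ^4/\ell$. Using~\eqref{eq:Gamma} again,
\[\Gamma_r(Qm)\leq CQ^4\eta m^{1/a},\]
with $C$ independent of $Q$ and $\eta$. As $\alpha>1/2$, we have $1/a>4$. Fix $Q$ with $CQ^4\leq Q^{1/a}$, and then fix $\eta$. Now $Qm$ lies in $(0,1)$ and satisfies~\eqref{eq:bad}. Iterating gives $Q^jm<1$ for all $j$, which is absurd.

Finally, let $m$ be the magnetization of the ring at $h$. If $mr^a$ exceeds a large constant, then
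\[hm\geq\Gamma(m)\geq\eta m^{1/a}-Cr^{-\alpha}m^2\geq\tfrac12\eta m^{1/a}.\]
Since $1/a-1=\delta$, this proves the bound. Let $L\to\infty$ for $M(\beta,h)$.
\end{proof}

By continuity of $D(n)$ in $\beta$, Lemmas~\ref{lem:D} and~\ref{lem:hyper} show that $\xi\to\infty$ also as $\beta\downarrow\beta_c$.

\begin{lemma}\label{lem:window}
If $8\leq L\leq N\xi$, then on $\T_L$, with constants depending on $N$,
\begin{equation}\label{eq:regular}
v_L\asymp1,\qquad G(0,x)\leq C(1+|x|)^{-2a},\qquad D(n)\geq cn^{2b}\ \text{ for }n\leq L.
\end{equation}
Conversely, if $1/B\leq v_L\leq B$, then $\xi\geq cL$ with $c$ depending on $B$.
\end{lemma}
\begin{proof}
The bound on $D$ comes from Lemma~\ref{lem:D}, and $v_L\geq L^{-2b}D(L/2)\geq c$. Lemma~\ref{lem:hyper} applies with $n=L/2$. Together with~\eqref{eq:Jensen} at $h=L^{-b}$, it gives $v_L\leq C$. Thus the two-point function $G^r$ of the cut-off satisfies $\sum_xG^r(0,x)\leq Cr^\alpha$ for all $r\leq L/2$.

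Apply~\eqref{eq:SL} with $S=\{|x|\leq k\}$ and average over $0\leq k<n$. This gives
\[\sum_{|z|\geq n}G^r(0,z)\leq Cr^{2\alpha}r^{2a}/n=Cr^\alpha\cdot r/n.\]
Since $u_4\leq0$,
\[G^{2r}(0,x)-G^r(0,x)\leq Cr^{-2b}\sum_{|z-z'|\leq2r}G^{2r}(0,z)G^{2r}(z',x)\leq Cr^{-2a}\min\{1,r/|x|\},\]
because $|x|\geq4r$ forces $|z|\geq|x|/4$ or $|z'-x|\geq|x|/4$. Summing over $r$, starting from $G^1(0,x)\leq C/|x|$, proves the bound on $G$.

For the converse, if $\beta>\beta_c$ then $D(L/2)\leq BL^{2b}$, and Lemma~\ref{lem:hyper} gives $m^*\leq CL^{-a}$. If $\beta<\beta_c$ and $L/\xi$ is large, then~\eqref{eq:phi} gives $v_L\leq2(\xi/L)^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:side}]
The upper bounds on $D$ and $M$ follow from Lemmas~\ref{lem:D} and~\ref{lem:hyper}, together with $D(n)\leq n\chi$ and $M\leq\chi h$ for $\beta<\beta_c$. The lower bounds on $M$ follow from~\eqref{eq:Mlower}, concavity in $h$, and $M\geq m^*$.

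Let $\beta>\beta_c$. By Lemma~\ref{lem:hyper} with $B=2C_0$, we have $D(n)>2C_0n^{2b}$ for some power of two $n\asymp\xi$. Then~\eqref{eq:Dyson} gives $D(n')\geq c\xi^{-2a}n'^2$ for $n'\geq n$. The other lower bounds on $D$ are in Lemma~\ref{lem:D}. It remains to prove two claims.

\begin{claim}\label{cl:chi}
If $\beta>\beta_c$ is close to $\beta_c$, then $\chi(\beta)\asymp\xi^\alpha$.
\end{claim}
Write $m:=\xi^{-a}$, and take $L$ large. Let $M(y)$ be the magnetization of any translation-invariant system between the cut-off at some $\ell\geq\xi$ and the full ring. Lemma~\ref{lem:hyper} gives the first bound in
\begin{equation}\label{eq:Mbounds}
M(y)\leq C_1m,\qquad M'(y)\geq c\xi^\alpha,\quad \forall y\in(0,\xi^{-b}].
\end{equation}
The second follows by concavity, since~\eqref{eq:Mlower} gives $M(C\xi^{-b})\geq2C_1m$. The same argument on $\Z$ gives $\chi\geq c\xi^\alpha$.

For the upper bound we need to control $M''$. By~\eqref{eq:LY}, $|M^{(k+1)}|\leq(k+1)!\,M(y)/y^{k+1}$ on $[y,\infty)$. The Landau--Kolmogorov inequality on a half-line~\cite{SC70} states that $\|g'\|_\infty\leq C_k\|g\|_\infty^{1-1/k}\|g^{(k)}\|_\infty^{1/k}$. Applied to the decreasing function $g=M'$, it yields
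\begin{equation}\label{eq:LK}
\frac{|M''(y)|}{M'(y)}\leq\frac{C_k}{y}\left(\frac{M(y)}{yM'(y)}\right)^{1/k}.
\end{equation}
Fix $k\geq\alpha/a$.

Let $M_\ell$ be the magnetization of the cut-off at $\ell$, and let $y_\ell$ be its inverse function, which is convex. Interpolate linearly, with parameter $\tau$, between the cut-offs at $\ell$ and $2\ell\leq L/2$. Put $e_\ell:=\epsilon_\ell-\epsilon_{2\ell}\asymp\ell^{-\alpha}$. Then
\[\partial_\tau M=e_\ell MM'+\frac12\sum_{x,z}\dot J(x)\langle\sigma_0;\sigma_x;\sigma_z\rangle_y.\]
By GHS, the inverse function therefore satisfies
\begin{equation}\label{eq:yflow}
0\leq\partial_\tau y(s)+e_\ell s\leq C\ell^{-2b}\,\frac{|M''|}{M'}(y(s)).
\end{equation}

For a small constant $\vartheta$, set
\[h_\ell:=\vartheta\ell^{-\alpha}m,\qquad s_\ell^-:=M_\ell(h_\ell/2),\qquad s_\ell^+:=M_\ell(h_\ell).\]
We consider only $\ell\geq\ell_0$, where $\ell_0/\xi$ is bounded and is large in terms of $\vartheta$. By~\eqref{eq:Jensen} and $D(\ell)\geq cm^2\ell^2$, we have $s_\ell^-\geq c_0m$ with $c_0$ independent of $\vartheta$. Choose $\vartheta$ so that $e_\ell c_0m\geq h_\ell$.

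For $s=s^\pm_{2\ell}$, the field $y(s)$ stays between $h_{2\ell}/2$ and $h_{2\ell}+e_\ell C_1m\leq\xi^{-b}$ during the interpolation. So~\eqref{eq:Mbounds}--\eqref{eq:yflow} give
\begin{equation}\label{eq:ystep}
0\leq y_{2\ell}(s)+e_\ell s-y_\ell(s)\leq\eta_\ell h_{2\ell}/2,\qquad \eta_\ell:=C(\xi/\ell)^a\leq1.
\end{equation}
In particular $y_\ell(s_{2\ell}^-)\geq e_\ell s_{2\ell}^-\geq h_\ell$, that is, $s_{2\ell}^-\geq s_\ell^+$. Let $d_\ell:=h_\ell/[2(s_\ell^+-s_\ell^-)]$. By convexity, $y_\ell'\geq d_\ell$ on $[s_\ell^+,1)$. Subtracting the two cases of~\eqref{eq:ystep} gives $d_\ell\leq(1+\eta_\ell)d_{2\ell}+e_\ell$. Since $\sum_\ell\eta_\ell\leq C$, we get
\[d_\ell\leq C(d_{L/2}+\ell^{-\alpha}).\]
The intervals $(s_\ell^-,s_\ell^+)$ are disjoint and lie in $[0,C_1m]$. So one of the first $j$ values of $\ell$ has $d_\ell\geq cj\ell^{-\alpha}$. Taking $j$ to be a large constant, we conclude that $d_{L/2}\geq c\xi^{-\alpha}$. Thus the magnetization of the full ring is $C\xi^\alpha$-Lipschitz on $[h_{L/2},\infty)$. Letting $L\to\infty$ proves Claim~\ref{cl:chi}.

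\begin{claim}\label{cl:LY}
Part (c) holds.
\end{claim}
Let $V$ be a finite interval with first zero $\theta_1$, and let $F(\x):=-\ln\langle\exp[i\sum_ux_u\sigma_u]\rangle$. By~\eqref{eq:CJN}, the Taylor coefficients of $F$ are nonnegative and increase with the couplings. We evaluate everything at the constant vector $x<\theta_1$, where the series converges. Put $\mu_u:=\partial_uF=-i\langle\sigma_u\rangle_{ix}$ and $\mu:=\max_u\mu_u$. These quantities increase with the couplings, and
\[\frac{\partial F}{\partial J_{uv}}=\mu_u\mu_v-\partial_u\partial_vF(x)+\partial_u\partial_vF(0)\leq\mu^2.\]
By~\eqref{eq:phi}, there is $k\leq C\xi$ with $\varphi_k\leq1/6$. Fix $u\in V$ and let $S:=V\cap[u-k,u+k]$. Removing the couplings between $S$ and $V\setminus S$ gives
\begin{equation}\label{eq:Fdiff}
F-F_{V\setminus S}\leq-\ln\big(1-x^2D(2k+1)/2\big)+Ck^{2a}\mu^2\leq1,
\end{equation}
provided that $x\leq c_1\xi^{-b}$ and $\mu\leq c_1\xi^{-a}$ for a small constant $c_1$.

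We now use the backbone expansion, as in~\cite{Aiz82}. For a set $E$ of edges, with $t_e:=\tanh J_e$, let
\[Z_E(z):=\sum_\sigma\sigma_z\,e^{ix\sum_y\sigma_y}\prod_{e\in E}(1+t_e\sigma_e),\]
where $\sigma_e$ is the product of the two spins of $e$. Let $Z_E$ be the same sum without $\sigma_z$ and with $x=0$. For $e=zz'\in E$ we have $Z_E(z)=Z_{E\setminus e}(z)+t_eZ_{E\setminus e}(z')$. Start from $z=u$ and the set $E$ of all edges. Apply this identity repeatedly to the first remaining edge at the current vertex, in a fixed order, until that vertex is isolated or lies outside $S$. Each resulting term is a walk $\pi$ with a set $\bar\pi$ of deleted edges, all of which meet $S$. We get
\[\mu_u=\sum_\pi p(\pi)\,e^{F-F_{E\setminus\bar\pi}}\,\mu^{E\setminus\bar\pi}_{\mathrm{end}(\pi)},\qquad p(\pi):=\frac{Z_{E\setminus\bar\pi}}{Z_E}\prod_{e\in\pi}t_e.\]
The walks that end at an isolated $z\in S$ have total weight at most $G(u,z)$, by the same expansion of $G(u,z)$; for them the last factor is $\tan x$. The walks that leave $S$ through $zz'$ have total weight at most $G_S(u,z)t_{zz'}$. Indeed, their weights increase if we keep only $zz'$ and the edges within $S$, and they then sum to this value.

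Under the assumptions of~\eqref{eq:Fdiff}, it follows that $\mu\leq e(\chi\tan x+\mu/6)$, and hence $\mu\leq2e\xi^\alpha\tan x$. This is less than $c_1\xi^{-a}$ for $x\leq c\xi^{-b}$. Since $\mu$ is continuous in $x$, vanishes at $0$ and diverges at $\theta_1$, we obtain $\theta\geq c\xi^{-b}$.

By~\eqref{eq:LY}, $(-1)^{k-1}\chi_{2k}/(2k)!=p_k/k$, where $p_k:=\lim_nn^{-1}\sum_j\theta_j^{-2k}$ and the $\theta_j$ are the zeros for $S_n$. The limit exists because the sum is superadditive in $n$, by~\eqref{eq:CJN}. We have $p_1=\chi/2$ and, by H\"older's inequality,
\[p_1(p_2/p_1)^{k-1}\leq p_k\leq p_1\theta^{2-2k}.\]
Also $M(\beta,h)\geq\chi h-2p_2h^3$ by~\eqref{eq:LY}. When $h$ is a large multiple of $\xi^{-b}$, part (a) gives $M\leq\chi h/2$. So $p_2/p_1\geq c\xi^{2b}$. This proves Claim~\ref{cl:LY} and the theorem.
\end{proof}

We turn to Proposition~\ref{prop:main}, starting with some facts about an arbitrary finite ferromagnet. A \textit{pair observable} is a sum $f=\sum f_{xy}\sigma_x\sigma_y$ with $f_{xy}\geq0$. A \textit{current} $\n$ assigns a nonnegative integer to each edge. It has weight $\prod_eJ_e^{\n_e}/\n_e!$, and $\partial\n$ is its set of vertices of odd degree. Let $\Sigma(A,B;\mathcal E)$ be the total weight of the pairs with $\partial\n_1=A$, $\partial\n_2=B$ and $\n_1+\n_2\in\mathcal E$, divided by that of all pairs with $\partial\n_1=\partial\n_2=\emptyset$. Connections and clusters refer to the edges where $\n_1+\n_2>0$. In a set of sources, $uv$ stands for $\{u\}\triangle\{v\}$. The switching lemma~\cite{GHS70,Aiz82} says that $\Sigma(A,B;\mathcal E)=\Sigma(A\triangle uv,B\triangle uv;\mathcal E)$ whenever $\mathcal E$ implies $u\lra v$. Define
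\begin{align*}
w_U^{vy}&:=\Sigma(vy,\emptyset;\text{the cluster of }v\text{ is }U),\\
K(u,x|v,y)&:=\Sigma(ux\triangle vy,\emptyset;\,u\lra x,\ v\lra y,\ u\not\lra v).
\end{align*}
Switching, and conditioning on the cluster of $v$ or of $u$, give
\begin{gather}
\langle\sigma_u\sigma_v;\sigma_x\sigma_y\rangle=K(u,x|v,y)+K(u,y|v,x),\label{eq:K1}\\
K(u,x|v,y)=\sum_Uw_U^{vy}G_{U^c}(u,x)=\sum_Uw_U^{ux}G_{U^c}(v,y).\label{eq:K2}
\end{gather}

\begin{lemma}\label{lem:general}
Let $T_U(u,x):=G_{U^c}(u,z)G_{U^c}(x,z')+G_{U^c}(u,z')G_{U^c}(x,z)$, where $z\neq z'$. Then
\begin{equation}\label{eq:Kder}
\frac{\partial K(u,x|v,y)}{\partial J_{zz'}}\leq2\sum_Uw_U^{vy}T_U(u,x)+2\sum_Uw_U^{ux}T_U(v,y).
\end{equation}
Moreover, for a pair observable $f$, $X=\sum_x\lambda(x)\sigma_x$ with $\lambda\geq0$, and $\zeta\in\mathbb R$,
\begin{equation}\label{eq:H}
\frac{\zeta^2\langle f;X^2\rangle}{2\langle e^{\zeta X}\rangle}\leq H_f(\zeta):=\langle f\rangle_{\zeta\lambda}-\langle f\rangle\leq\frac{\zeta^2}{2}\langle f;X^2\rangle.
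\end{equation}
\end{lemma}
\begin{proof}
Differentiating the normalization in $K$ gives $-2G(z,z')K$. Differentiating the weights gives the pairs with a marked unit of current on $zz'$, either in $\n_1$ or in $\n_2$.

Suppose first that the marked edge lies outside the union $W$ of the clusters of $u$ and $v$. Conditioning on $W$ produces a factor $2G_{W^c}(z,z')$, so these pairs contribute at most $2G(z,z')K$.

Suppose next that it lies in the cluster of $u$. Condition on the cluster $U$ of $v$ and remove the marked unit. We get at most $w_U^{vy}$ times the following expression, computed in $U^c$:
\[\Sigma(ux\triangle zz',\emptyset;u\lra z)+\Sigma(ux\triangle zz',\emptyset;u\lra z')+\Sigma(ux,zz';u\lra z).\]
By switching, this is at most $2T_U(u,x)$. The remaining case is symmetric, and~\eqref{eq:Kder} follows.

The lower bound in~\eqref{eq:H} is obtained by keeping one term of $\langle f;\cosh\zeta X\rangle$. For the upper bound, let $\phi_S(\h)$ be the expectation of $\exp[\sum_{x\in S}h_x\sigma_x]$ in the zero-field model on $S$. By~\cite[Lemma~1]{CJN26}, whose weights are the $w_U^{ux}$ above, and analytic continuation,
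\[\langle\sigma_u;\sigma_x\rangle_{\h}=\sum_Uw_U^{ux}\,\big(\phi_{U^c}(\h)/\phi_V(\h)\big)^2.\]
Differentiate in $h_v$ and symmetrize in $u,v$, as in~\cite{CJN26}. If $m^U_v$ denotes the magnetization at $v$ of the model on $U^c$, which is zero for $v\in U$, the result is
\[\langle\sigma_u\sigma_v;\sigma_x\rangle_{\h}=\sum_U\big(w_U^{ux}m_v^U+w_U^{vx}m_u^U\big)\big(\phi_{U^c}(\h)/\phi_V(\h)\big)^2.\]
For $\h\geq0$ we have $\phi_{U^c}\leq\phi_V$ and $m_v^U\leq G_{U^c}(v,\h)$. By~\eqref{eq:K1} and~\eqref{eq:K2}, $H_f'(\zeta)\leq\zeta\langle f;X^2\rangle$ for $\zeta\geq0$. Since $H_f$ is even, this completes the proof.
\end{proof}

Return to the ring, and assume that $8\leq L\leq N\xi$. Constants may now depend on $N$. For $r\leq L$, define
\[\lambda_r(x):=\frac{r^b}{(r+|x|)^{2b}},\qquad X_r:=\sum_x\lambda_r(x)\sigma_x,\qquad q_r(f):=\langle f;X_r^2\rangle.\]
From~\eqref{eq:regular} and $(r+|x|)(r+|y|)\geq r|x-y|$, we get
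\begin{equation}\label{eq:lambda}
\sum_x\lambda_r(x)\asymp r^a,\quad G(x,\lambda_r)\leq Cr^{-a},\quad \langle X_r^2\rangle\leq C,\quad \lambda_r(x)\lambda_r(y)\leq|x-y|^{-2b}.
\end{equation}
The next lemma says that, up to constants, the single observable $X_r^2$ carries all the correlation between pair observables across scale $r$.

\begin{lemma}\label{lem:factor}
Let $f,g$ be pair observables.
\begin{enumerate}[(a)]
\item For $r\leq L$, $\langle g;f\rangle\geq c\,q_r(g)q_r(f)$.
\item If $r\leq L/4$, $g$ is supported in $\{|x|\leq r/2\}$ and $f$ in $\{|x|\geq2r\}$, then $\langle g;f\rangle\leq Cq_r(g)q_r(f)$.
\item For $r,g$ as in (b) and $|y|\geq2r$, $\langle g;X_r\sigma_y\rangle\leq Cq_r(g)G(y,\lambda_r)$.
\item For $r,g$ as in (b), $q_r(g)$ is comparable to the covariance of $g$ and $(\sum_{|x|\leq r}\lambda_r(x)\sigma_x)^2$ in the model on the interval $[-r,r]$.
\end{enumerate}
\end{lemma}
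\begin{proof}
We drop the subscript $r$. A \textit{subsystem} is a choice of nonnegative couplings bounded by those of the ring. Subsystems inherit the upper bounds in~\eqref{eq:regular} and~\eqref{eq:lambda}. A pair $zz'$ \textit{crosses} if $|z|\leq r<|z'|$. A vertex $u$ is \textit{remote} if $|u|\leq r/2$ or $|u|\geq2r$. These two notions are used only when $r\leq L/4$.

Let $\mathbf A$ be the couplings $\varepsilon\lambda(x)\lambda(y)$. For a small constant $\varepsilon$, they form a subsystem. If $\J'$ is a subsystem, the Hubbard--Stratonovich transformation represents $\J'+\mathbf A$ as a mixture of the systems $\J'$ in the fields $\zeta\lambda$. The density of $\zeta$ is proportional to $e^{-\zeta^2/2\varepsilon}\langle e^{\zeta X}\rangle'$, and $\E[\zeta\mid\sigma]=\varepsilon X$. By~\eqref{eq:LY}, we can fix $\varepsilon$ so that this density lies between $ce^{-\zeta^2/2\varepsilon}$ and $Ce^{-\zeta^2/4\varepsilon}$. The same is true on any subset of the ring.

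Call a function $\Psi\geq0$ on the ring \textit{tame} if
\[\Psi(x)\leq C_2r^{-a}\Psi(\lambda)\quad\text{whenever }3r/4\leq|x|\leq5r/4,\]
where $C_2$ is a large constant. Tame functions form a convex cone which contains the positive constants.

\begin{claim}\label{cl:tame}
In every subsystem, $G'(u,\cdot)$ is tame for remote $u$. If $\Psi(z,z')$ is tame in each variable and $0<\eta\leq1/4$, then
\begin{equation}\label{eq:cross}
\sum_{zz'\text{ crosses}}J_{zz'}\Psi(z,z')\leq C\Psi(\lambda,\lambda),\qquad \sum_{\substack{zz'\text{ crosses}\\|z-z'|\leq\eta r}}J_{zz'}\Psi(z,z')\leq C\eta^{2a}\Psi(\lambda,\lambda).
\end{equation}
\end{claim}
The first assertion is trivial for $r<16$. Otherwise apply~\eqref{eq:SL} with $S=\{y:|y-x|\leq k\}$, which does not contain $u$, and average over $r/8\leq k<r/4$. The coefficient of $G'(z,u)$ vanishes unless $|z-x|>r/8$, and is at most
\[C\sum_{|y-x|<r/4}(1+|y-x|)^{-2a}J_{yz}\min\{1,|y-z|/r\}.\]
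The terms with $|y-x|\leq|z-x|/2$ contribute at most $Cr^\alpha|z-x|^{-2b}$. The others have $|y-x|>r/16$ and occur only if $|z-x|<r/2$; they contribute at most $Cr^{-2a}r^{2a}/r$. So the coefficient is at most $Cr^{-a}\lambda(z)$, as required.

The crossing pairs of length at most $\eta r$ have total coupling at most $C(\eta r)^{2a}$, and $\Psi(z,z')\leq Cr^{-2a}\Psi(\lambda,\lambda)$ for each of them. Longer crossing pairs satisfy $J_{zz'}\leq C_\eta\lambda(z)\lambda(z')$. This proves Claim~\ref{cl:tame}.

\begin{claim}\label{cl:stable}
Let $\J'\leq\J''$ be subsystems with $\J''-\J'\leq\mathbf A$ on all pairs which do not cross. If the pair observable $f$ is supported on remote vertices, then $q'(f)\asymp q''(f)$. If $\J''-\J'\leq\mathbf A$ on all pairs, then $q''(f)\leq Cq'(f)$ for every pair observable $f$.
\end{claim}
Interpolate linearly between the two subsystems, and put $\psi(z,z'):=\langle f;\sigma_z\sigma_{z'}\rangle$. We have
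\[\langle X^2;\sigma_z\sigma_{z'}\rangle=u_4(X,X,\sigma_z,\sigma_{z'})+2G(\lambda,z)G(\lambda,z').\]
Differentiate this identity in the couplings, in the direction given by the coefficients of $f$. By~\eqref{eq:CJN}, the derivative of $u_4$ is nonpositive. Hence
\[\frac{\partial q(f)}{\partial J_{zz'}}=\langle f;X^2;\sigma_z\sigma_{z'}\rangle\leq Cr^{-a}\big[\psi(\lambda,z)+\psi(\lambda,z')\big].\]
Summed against $\mathbf A$, the right side is at most $Cq(f)$. If $f$ is supported on remote vertices, then $\psi$ is tame in each variable, by~\eqref{eq:K1}, \eqref{eq:K2} and Claim~\ref{cl:tame}. By~\eqref{eq:cross}, the sum over crossing pairs is then also at most $Cq(f)$. Gronwall's lemma gives $q''(f)\leq Cq'(f)$ in both cases.

For the reverse bound, let $\J^*$ equal $\J''$ on the crossing pairs of length at most $\eta r$, and $\J'$ elsewhere. By~\eqref{eq:cross} and the bound just proved, $\langle f\rangle^*-\langle f\rangle'\leq C\eta^{2a}q'(f)$. Using both sides of~\eqref{eq:H} with $\zeta=1$,
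\[\tfrac12q^*(f)\geq\langle f\rangle^*_\lambda-\langle f\rangle^*\geq\langle f\rangle'_\lambda-\langle f\rangle'-C\eta^{2a}q'(f)\geq(c-C\eta^{2a})q'(f).\]
Fix $\eta$ small enough that $q^*(f)\geq cq'(f)$. The remaining couplings $\J''-\J^*$ define a pair observable $Y$ whose coefficients are bounded by those of $CX^2$. As they are turned on, the derivative of $q(f)$ is
\[\langle f;X^2Y\rangle-\langle f;X^2\rangle\langle Y\rangle-\langle f;Y\rangle\langle X^2\rangle\geq-Cq(f).\]
So $q''(f)\geq cq^*(f)$, which proves Claim~\ref{cl:stable}.

\begin{claim}\label{cl:glue}
If a subsystem has couplings at least $\mathbf A$, then for every set $W$ its two-point functions satisfy $G_W(u,x)\geq c\,G_W(u,\lambda)G_W(x,\lambda)$.
\end{claim}
Work on $W$, and write the couplings as $\J'+\mathbf A$. Let $m_u(\zeta)$ be the magnetization of $\J'$ in the field $\zeta\lambda$. It is odd in $\zeta$, and for $\zeta\geq0$,
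\[\zeta e^{-C\zeta^2}G_W'(u,\lambda)\leq m_u(\zeta)\leq\zeta G_W'(u,\lambda).\]
Now $G_W(u,x)\geq\E[m_u(\zeta)m_x(\zeta)]$, while $\varepsilon G_W(u,\lambda)=\E[\zeta m_u(\zeta)]$. Claim~\ref{cl:glue} follows.

\smallskip
To prove (a), write the couplings of the ring as $\J'+\mathbf A$. The conditional covariance of $g$ and $f$ given $\zeta$ is nonnegative. So, with an independent copy $\tilde\zeta$ of $\zeta$ and with $H$ computed in $\J'$,
\[\langle g;f\rangle\geq\tfrac12\E\big[(H_g(\zeta)-H_g(\tilde\zeta))(H_f(\zeta)-H_f(\tilde\zeta))\big].\]
Both functions increase with $|\zeta|$, so the integrand is nonnegative. By~\eqref{eq:H}, it is at least $cq'(g)q'(f)$ when $1\leq\zeta\leq2$ and $|\tilde\zeta|$ is less than a small constant. The last part of Claim~\ref{cl:stable} gives (a).

To prove (b), let $\J^0$ be $\J'$ with its crossing couplings removed. The system $\J^0+\mathbf A$ differs from the ring only on crossing pairs. Interpolate linearly between them, and let $u,v,x,y$ be remote. By~\eqref{eq:Kder} and Claim~\ref{cl:tame}, the derivative of $K(u,x|v,y)$ is at most
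\[C\sum_Uw_U^{vy}G_{U^c}(u,\lambda)G_{U^c}(x,\lambda)+C\sum_Uw_U^{ux}G_{U^c}(v,\lambda)G_{U^c}(y,\lambda).\]
By Claim~\ref{cl:glue} and~\eqref{eq:K2}, this is at most $CK(u,x|v,y)$. So $\langle g;f\rangle$ is at most a constant times its value in $\J^0+\mathbf A$. In that system, $g$ and $f$ are independent given $\zeta$. By~\eqref{eq:H}, their covariance is at most
\[\E[H^0_g(\zeta)H^0_f(\zeta)]\leq Cq^0(g)q^0(f),\]
and Claim~\ref{cl:stable} gives (b).

For (c), let $|v|\leq r/2$. Inequality~\eqref{eq:SL} with $S=\{|z|>r\}$ and Claim~\ref{cl:tame} give $G_{U^c}(v,y)\leq CG_{U^c}(v,\lambda)G(y,\lambda)$. Insert this into~\eqref{eq:K1} and~\eqref{eq:K2}. Part (d) is Claim~\ref{cl:stable} applied to the removal of all crossing couplings.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For $2\leq r\leq L$, put
\[g_r:=\sum_{1\leq x\leq r/2}J(x)\sigma_0\sigma_x,\qquad \kappa(r):=q_r(f_L),\qquad p(x):=\langle\sigma_0\sigma_x;f_L\rangle.\]
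By translation invariance, $\Lambda_L\asymp L\langle g_L;f_L\rangle$. Since $u_4\leq0$, we have $\kappa(r)\leq2\langle X_r^2\rangle v_L\leq C$. Define
\[\rho_{R,L}:=\frac LR\,\kappa(R/4).\]

We first show that, for $2\leq\ell\leq L$,
\begin{equation}\label{eq:seed}
q_\ell(\sigma_0\sigma_x)\geq c\ell^{-2a},\quad \forall x\in(\ell/4,\ell/2].
\end{equation}
Let $\zeta$ be a large constant. The field $\zeta\lambda_\ell$ is at least $h:=\zeta(4\ell)^{-b}$ on $\{|z|\leq\ell\}$. Suppose that $h\leq1$. Averaging over the intervals of $\lfloor h^{-1/b}\rfloor$ sites which contain $0$, or $x$, we see from~\eqref{eq:Mlower} that both spins have magnetization at least $c\zeta^{1/\delta}\ell^{-a}$. By~\eqref{eq:H} and~\eqref{eq:regular},
\[\tfrac12\zeta^2q_\ell(\sigma_0\sigma_x)\geq(c\zeta^{2/\delta}-C)\ell^{-2a},\]
which gives~\eqref{eq:seed}. If $h>1$, then $\ell$ is bounded, and $q_\ell(\sigma_0\sigma_x)\geq c\operatorname{Var}(\sigma_0\sigma_x)\geq c$ because the couplings are summable.

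Next, $\sum_z\lambda_r(z)\lambda_r(z+x)\geq cr(r+|x|)^{-2b}$. Translation invariance, Lemma~\ref{lem:factor}(a) and~\eqref{eq:seed} therefore give
\begin{equation}\label{eq:relevant}
\frac{\kappa(r)}r\geq c\sum_x\frac{p(x)}{(r+|x|)^{2b}}\geq c\sum_{r\leq\ell\leq L}\frac{\kappa(\ell)}{\ell}.
\end{equation}
The first inequality at $r=L$, together with $p(x)\geq q_L(\sigma_0\sigma_x)$ and~\eqref{eq:seed}, shows that $\kappa(L)\geq c$. By~\eqref{eq:relevant}, the last sum grows by a factor at least $1+c$ each time $r$ is halved. Hence
\begin{equation}\label{eq:growth}
(L/r)\,\kappa(r)\geq c(L/r)^c.
\end{equation}
This proves the bounds on $\rho_{R,L}$.

Let $r=R/4$. Split the total spin into its parts $S_{\rm in}$ on $\{|x|<2r\}$ and $S_{\rm out}$ on the complement. Then
\[\langle g_L;f_L\rangle=L^{-2b}\langle g_r;S_{\rm out}^2\rangle+L^{-2b}\langle g_r;S_{\rm in}(S_{\rm in}+2S_{\rm out})\rangle+\langle g_L-g_r;f_L\rangle.\]
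By Lemma~\ref{lem:factor}(b), the first term is at most $Cq_r(g_r)\kappa(r)$. The coefficients of $S_{\rm in}$ are bounded by those of $Cr^bX_r$, and $\sum_yG(y,\lambda_r)\leq Cr^aL^\alpha$. So Lemma~\ref{lem:factor}(c) and~\eqref{eq:growth} bound the second term by
\[CL^{-2b}r^b(r^b+r^aL^\alpha)q_r(g_r)\leq C(r/L)q_r(g_r)\leq Cq_r(g_r)\kappa(r).\]
By~\eqref{eq:relevant}, the third term is at most $C\kappa(r)/r$, and $q_r(g_r)\geq c/r$ by~\eqref{eq:seed}. Lemma~\ref{lem:factor}(a) supplies a matching lower bound, so
\begin{equation}\label{eq:Lambda}
\Lambda_L\asymp L\,q_r(g_r)\kappa(r).
\end{equation}
By Lemma~\ref{lem:factor}(d), $q_r(g_r)$ has the same order on $\T_L$ and on $\T_R$. On $\T_R$ we have $\kappa(r)\asymp1$. Thus~\eqref{eq:Lambda} for $\T_R$ gives
\begin{equation}\label{eq:qg}
\Lambda_{4r}\asymp r\,q_r(g_r),
\end{equation}
and $\Lambda_L\asymp\rho_{R,L}\Lambda_R$ follows.

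Finally, $\kappa(r)=\langle X_r^2f_L\rangle-\langle X_r^2\rangle v_L$ is a difference of increasing functions of $\beta$. The coefficients of $X_r^2$ are at most $(L/r)^{2b}$ times those of $f_L$. By~\eqref{eq:CJN}, $\partial_\beta\langle f_L^2\rangle\leq6v_L\Lambda_L$. Hence $|\partial_\beta\kappa(r)|\leq C(L/r)^{2b}\Lambda_L$, and the bound on $\rho_{R,L}'$ follows from $2b<2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:window}, there is $B$ such that $2/B\leq v_L(\beta)\leq B/2$ whenever $8\leq L\leq\xi(\beta)$. For large $L$, the converse part of that lemma shows that there are $\beta_-<\beta_c<\beta_+$ in $[\beta_c/2,2\beta_c]$ with $v_L(\beta_-)=1/B$ and $v_L(\beta_+)=B$. Put $W_L:=[\beta_-,\beta_+]$. Then
\begin{equation}\label{eq:W}
\xi(\beta)\geq cL\ \text{ for }\beta\in W_L,\qquad \xi(\beta)<L\ \text{ for }\beta\notin W_L.
\end{equation}
So Proposition~\ref{prop:main} applies on $W_L$, with one fixed $N$, at all scales up to $L$. In particular, for some $c_2>0$,
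\[\int_{W_L}\Lambda_R\,d\beta\leq C(R/L)^{c_2}\int_{W_L}\Lambda_L\,d\beta\leq C(R/L)^{c_2}.\]

Let $n_0:=0$, $n_{j+1}:=n_j+1+\lfloor c_2n_j/3\rfloor$ and $R_j:=\max\{8,2^{-n_j}L\}$. The oscillation of $\rho_{R_{j+1},R_j}$ on $W_L$ is at most
\[C\,2^{3(n_{j+1}-n_j)}\,2^{-c_2n_j}\leq C\]
as long as $R_j>8$. This function is also at least $c$, so any two of its values on $W_L$ have bounded ratio. We reach $R_j=8$ after at most $C\ln\ln L$ steps, and $\Lambda_8\asymp1$. Multiplying the relations $\Lambda_{R_j}\asymp\rho_{R_{j+1},R_j}\Lambda_{R_{j+1}}$, we obtain
\[(\ln L)^{-C}\leq\Lambda_L(\beta)/\Lambda_L(\beta_c)\leq(\ln L)^C,\quad \forall\beta\in W_L.\]
The integral of $\Lambda_L$ over each of $[\beta_-,\beta_c]$ and $[\beta_c,\beta_+]$ is of order one. Therefore
\begin{equation}\label{eq:Kesten}
(\ln L)^{-C}\leq|\beta_\pm-\beta_c|\,\Lambda_L(\beta_c)\leq(\ln L)^C.
\end{equation}

Let $\ell=\ell(t)\geq8$ be the smallest power of two with $t\Lambda_\ell(\beta_c)\geq1$. Proposition~\ref{prop:main} holds at $\beta_c$ at all scales. It gives $t^{-c}\leq\ell\leq t^{-C}$ and $t\Lambda_\ell(\beta_c)\asymp1$ for small $t$. Let $C_3$ be large. If $L\asymp\ell(\ln\ell)^{C_3}$, then the lower bound on $\rho$ and~\eqref{eq:Kesten} show that neither of $\beta_c\pm t$ lies in $W_L$. If $L\asymp\ell(\ln\ell)^{-C_3}$, they show that both do. By~\eqref{eq:W},
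\begin{equation}\label{eq:xi}
\xi(\beta_c-t)\approx\ell(t)\approx\xi(\beta_c+t).
\end{equation}
Together with Theorem~\ref{thm:side}, this proves Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Everything except the specific heat follows from Theorem~\ref{thm:side}, \eqref{eq:xi} and $t^{-c}\leq\ell(t)\leq t^{-C}$. Now take $\beta=\beta_c$. By Proposition~\ref{prop:main}, $\ell(1/\Lambda_L)\asymp L$, so $\Lambda_L=L^{1/\nu+o(1)}$. By~\eqref{eq:qg}, $\omega_r:=rq_r(g_r)^2=r^{2/\nu-1+o(1)}$, uniformly in $L\geq4r$. It thus suffices to show that
\[c\max_{2\leq r\leq L/4}\omega_r\leq\mathcal C_L\leq C\sum_{2\leq r\leq L/4}\omega_r.\]
We use that $\lambda_r$ is comparable to its translates by at most $8r$. For the lower bound, apply Lemma~\ref{lem:factor}(a) to $g_r$ and its translates by $1,\dots,r$.

For the upper bound, write $\mathcal C_L$ as a sum over pairs of edges $e,e'$, where $e=\{0,x\}$ is not longer than $e'$. Pairs whose union has diameter at most $8$ contribute at most $C$. Consider those with diameter in $(4r,8r]$. If $e'$ has length at most $r/2$, then Lemma~\ref{lem:factor}(b) applies, and these pairs contribute at most $C\omega_r$. The longer edges $e'$ have coefficients bounded by those of $CX_r^2$. Since $q_r(\sigma_0\sigma_x)\leq Cr^{-2a}$ and $rq_r(g_r)\geq c$, they contribute at most
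\[Cq_r(g_{16r})\leq C\big(q_r(g_r)+1/r\big)\leq C\omega_r.\qedhere\]
\end{proof}

\subsection*{AI statement}
An AI system chose the problem, found the proofs and wrote this paper. It has not been checked by a human referee.

\end{document}
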